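\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[A Khintchine-type theorem for Riesz sequences]{A Khintchine-type theorem for arithmetic progressions in exponential Riesz sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\varphi$ be a non-decreasing function. We prove that every subset of the circle of positive measure admits an exponential Riesz sequence containing arbitrarily long arithmetic progressions, of length $N$ and step $O(\varphi(N))$, if and only if $\sum\varphi(N)/N^{2}=\infty$. When the series converges, $\varphi$ is the exact optimal growth rate of the step for some set. This extends a theorem of Londner from powers of $N$ to all rates. We also determine all inclusions between the corresponding classes of sets, and characterize each class geometrically.

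The main step is a proof of Khintchine's theorem with a moving target, which was conjectured by Hauke and Ram\'irez.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Preliminaries}

We work on the circle $\T=\R/\Z$, of total measure $1$. Let $\cS\subset\T$ have positive measure and let $\Lambda\subset\Z$. The system $E(\Lambda)=\{e^{2\pi i\lambda t}\}_{\lambda\in\Lambda}$ is a \emph{Riesz sequence} in $L^{2}(\cS)$, with \emph{Riesz bounds} $A,B>0$, if
\[
A\sum|a_{\lambda}|^{2}\le\int_{\cS}\Big|\sum a_{\lambda}e^{2\pi i\lambda t}\Big|^{2}dt\le B\sum|a_{\lambda}|^{2}
\]
for all finitely supported $\{a_\lambda\}_{\lambda\in\Lambda}$. One may always take $B=1$.

We write $\|x\|$ for the distance from $x$ to $\Z$. The letters $c,C$ stand for positive absolute constants, unless a dependence is indicated.

\subsection{Density}

By Landau's theorem \cite{Lan}, the frequencies of a Riesz sequence in $L^{2}(\cS)$ have upper density at most $|\cS|$. Bourgain and Tzafriri \cite{BT} showed that positive density can be achieved for every $\cS$. By Szemer\'edi's theorem, every $\cS$ therefore has a Riesz sequence whose frequencies contain arbitrarily long arithmetic progressions. No such set of frequencies works for all $\cS$ at once (Miheev \cite{Mih}).

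\subsection{Riesz sequences and arithmetic progressions}

How small can the step $\ell$ of these progressions be in terms of their length $N$? We say that $\cS$ \emph{admits the pairs} $(\ell_j,N_j)$ if there is a Riesz sequence $E(\Lambda)$ in $L^{2}(\cS)$ such that, for each $j$, the set $\Lambda$ contains a translate of $\{\ell_j,2\ell_j,\dots,N_j\ell_j\}$. It is always understood that $N_j\to\infty$.

Bownik and Speegle \cite{BS} found a set which admits no pairs with $\ell_j=o(N_j^{1/2}\log^{-3}N_j)$. The critical exponent was identified by Londner and Olevskii.

\begin{thm*}[\cite{LO}]
Every set of positive measure admits pairs with $\ell_j=O(N_j)$. Some set of positive measure admits no pairs with $\ell_j=O(N_j^{\alpha})$, for any $\alpha<1$.
\end{thm*}

Londner then showed that every intermediate exponent occurs.

\begin{thm*}[\cite{Lon}]
For each $\alpha\in(0,1]$ there is a set which admits pairs with $\ell_j=O(N_j^{\alpha})$, but no pairs with $\ell_j=O(N_j^{\beta})$, for any $\beta<\alpha$.
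\end{thm*}

A related obstruction for real frequencies is given by Lee \cite{Lee}. These results do not decide whether linear growth is ever needed, or which rates other than powers can occur. We answer both questions.

\subsection{Moving targets}

The answer depends on a problem in metric Diophantine approximation. Let $\psi$ be non-increasing with $\sum\psi(q)=\infty$. By the theorems of Khintchine and Sz\"usz \cite{Szu}, for each fixed $\gamma$ and almost every $t$ the inequality $\|qt-\gamma\|<\psi(q)$ has infinitely many solutions $q$. Schmidt \cite{Sch} counted these solutions asymptotically.

Hauke and Ram\'irez \cite[Conjecture 2]{HR} conjectured that there are still infinitely many solutions when $\gamma$ is replaced by an arbitrary sequence $\gamma_q$. The best result known to us is the following.

\begin{thm*}[Michaud and Ram\'irez, \cite{MR}]
The conjecture holds if the $\gamma_q$ take finitely many values. It also holds if $\sum\psi(q)(\log q)^{-1/2-\eps}=\infty$ for some $\eps>0$.
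\end{thm*}

In \cite{MR} the factor $(\log q)^{\eps}$ is further reduced to a product of iterated logarithms. The recent preprint \cite{OAI} on the weak inhomogeneous Duffin--Schaeffer conjecture allows non-monotone $\psi$, but keeps $\gamma$ fixed.

\section{Results}

\subsection{The classes $\cA(\varphi)$}

\begin{defn*}
A \emph{rate} is a non-decreasing function $\varphi:\N\to[1,\infty)$. The class $\cA(\varphi)$ consists of the sets $\cS\subset\T$ of positive measure which admit pairs with $\ell_j=O(\varphi(N_j))$. The rate $\varphi$ is \emph{optimal} for $\cS$ if $\cS\in\cA(\varphi)$ and $\cS$ admits no pairs with $\ell_j=o(\varphi(N_j))$.
\end{defn*}

The classes of \cite{Lon} correspond to $\varphi(N)=N^{\alpha}$. Our main result identifies the optimal rates, with no regularity assumption on $\varphi$.

\begin{thm}\label{thm:main}
Let $\varphi$ be a rate.
\begin{enumerate}
\item[(i)] If $\sum\varphi(N)/N^{2}<\infty$, then for every $\eps>0$ the rate $\varphi$ is optimal for some closed set $\cS$ with $|\cS|>1-\eps$.
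\item[(ii)] If $\sum\varphi(N)/N^{2}=\infty$, then $\varphi$ is optimal for no set. In fact, every set $\cS$ of positive measure admits pairs with $\ell_j=o(\varphi(N_j))$. For any $\eps\in(0,|\cS|)$, the Riesz sequence can be chosen with bounds $|\cS|-\eps$ and $|\cS|+\eps$.
\end{enumerate}
\end{thm}

Thus linear growth is never optimal. Every set admits steps of size $o(N/(\log N\log\log N))$, while for each $\eps>0$ some set requires steps of order $N/(\log N)^{1+\eps}$. Londner's theorem follows from part (i), applied to $N^{\alpha}$ if $\alpha<1$ and to $N/\log^{2}N$ if $\alpha=1$.

We can also compare any two classes.

\begin{thm}\label{thm:order}
Let $\varphi_1,\varphi_2$ be rates. Then $\cA(\varphi_1)\subset\cA(\varphi_2)$ if and only if at least one of the following holds:
\begin{enumerate}
\item[(a)] $\sum\varphi_2(N)/N^{2}=\infty$;
\item[(b)] there is $K\in\N$ such that $\varphi_1(N)\le K\varphi_2(KN)$ for all $N$.
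\end{enumerate}
\end{thm}

Taking $\varphi_1(N)=N$, we see that $\cA(\varphi)$ contains all sets of positive measure exactly when $\sum\varphi(N)/N^{2}=\infty$. If one asks for progressions of \emph{every} length, the threshold is instead linear.

\begin{thm}\label{thm:every}
Let $0<\eps<|\cS|$. There is a Riesz sequence $E(\Lambda)$ in $L^{2}(\cS)$, with bounds $|\cS|\pm\eps$, such that for every $N$ the set $\Lambda$ contains a progression of length $N$ and step at most $C(\eps)N$.

Conversely, if $\varphi$ is a rate with $\liminf\varphi(N)/N=0$, then some set of positive measure admits no pairs $(\ell_N,N)_{N\ge1}$ with $\ell_N=O(\varphi(N))$.
\end{thm}

\subsection{On the structure of sets in $\cA(\varphi)$}

Up to normalization, the multiplicity function introduced in \cite{Lon} is
\[
w_{\ell}(\tau)=\frac1\ell\sum_{k=0}^{\ell-1}\one_{\cS}\Big(\frac{\tau+k}{\ell}\Big),\qquad\tau\in\T .
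\]
It is shown there that $\cS\in\cA(N^{\alpha})$ if, for infinitely many $\ell$, the function $w_\ell$ is bounded below outside a set of measure $O(\ell^{-1/\alpha})$. The Logvinenko--Sereda theorem yields a condition which is also necessary.

\begin{thm}\label{thm:structure}
A set $\cS$ belongs to $\cA(\varphi)$ if and only if there are $\delta,L>0$ and pairs $(\ell_j,N_j)$, with $N_j\to\infty$ and $\ell_j=O(\varphi(N_j))$, such that
\begin{equation}\label{eq:thick}
\int_I w_{\ell_j}\ge\delta|I|\quad\text{for every arc $I$ of length $L/N_j$.}
\end{equation}
\end{thm}

\subsection{Khintchine's theorem with a moving target}

To obtain \eqref{eq:thick} we must control the worst arc $I$, whose position depends on $\ell$ in an arbitrary way. The next estimate does this, and it is the main new ingredient of the paper.

\begin{thm}\label{thm:moving}
Let $\psi:\N\to(0,1]$ be non-increasing, and let $I_1,I_2,\dots\subset\T$ be arbitrary arcs, possibly empty, with $|I_q|\le\psi(q)$. For $Q\in\N$ put $\Psi=\sum_{q\le Q}\psi(q)$. Then
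\[
\int_{\T}\Big|\sum_{q\le Q}\big(\one_{I_q}(qt)-|I_q|\big)\Big|\,dt\le C\sqrt{\Psi\log(2+\Psi)} .
\]
\end{thm}

It implies the conjecture of Hauke and Ram\'irez, together with an asymptotic formula.

\begin{cor}\label{cor:khintchine}
Let $\psi:\N\to(0,1/2]$ be non-increasing with $\sum\psi(q)=\infty$, and let $\gamma_1,\gamma_2,\dots$ be any real numbers. Then for almost every $t$,
\[
\#\{q\le Q:\|qt-\gamma_q\|<\psi(q)\}\sim2\sum_{q\le Q}\psi(q)\qquad(Q\to\infty).
\]
\end{cor}

\begin{rem*}
Monotonicity is used throughout. We do not address the non-monotone problem \cite[Question 1]{HR}.
\end{rem*}

\section{The classes $\cA(\varphi)$}

In this section we treat first the convergent rates, and then the divergent ones, for which we assume Theorem \ref{thm:moving}. That theorem is proved independently in Section \ref{sec:moving}. The sufficiency of (b) in Theorem \ref{thm:order} is proved in Section \ref{sec:mult}.

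\subsection{Progressions and arcs}

Let $\cP_N$ be the set of polynomials $P(t)=\sum_{k=1}^{N}a_ke^{2\pi ikt}$ with $\sum|a_k|^{2}=1$. For every bounded measurable $f$ on $\T$,
\begin{equation}\label{eq:change}
\int_{\cS}f(\ell t)\,dt=\int_{\T}f\,w_\ell .
\end{equation}
So the best lower Riesz bound of a progression of step $\ell$ and length $N$ is
\[
A_{\cS}(\ell,N)=\min_{P\in\cP_N}\int_{\T}|P|^{2}w_\ell .
\]

\begin{lem}\label{lem:arcs}
\textup{(a)} For every arc $I$ of positive length,
\[
A_{\cS}(\ell,N)\le N\int_Iw_\ell+\frac1{N|I|}.
\]
\textup{(b)} Let $M\in\N$, and suppose that $\big|M\int_Iw_\ell-\sigma\big|\le\eps$ for all arcs $I$ of length $1/M$. Then
\[
\Big|\int_{\T}|P|^{2}w_\ell-\sigma\Big|\le\eps+\frac{4\pi N}{M}\qquad(P\in\cP_N).
\]
\end{lem}

\begin{proof}
(a) Let $t_0$ be the centre of $I$, and take $P(t)=N^{-1/2}\sum_{k=1}^{N}e^{2\pi ik(t-t_0)}$. On $I$ use $|P|^{2}\le N$. Outside $I$ use $w_\ell\le1$ and $|P(t)|^{2}\le(4N\|t-t_0\|^{2})^{-1}$.

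(b) Cut $\T$ into $M$ equal arcs, and let $\bar w$ be equal on each of them to the mean of $w_\ell$ there. Then $|\int|P|^{2}\bar w-\sigma|\le\eps$. On each of these arcs $J$, the function $w_\ell-\bar w$ has mean zero and modulus at most $1$, and the oscillation of $|P|^{2}$ is at most $\int_J2|PP'|$. Hence
\[
\Big|\int_\T|P|^{2}(w_\ell-\bar w)\Big|\le\frac2M\int_\T|PP'|\le\frac{4\pi N}{M}.\qedhere
\]
\end{proof}

\subsection{Uniting blocks}

The following device comes from \cite[Lemma 8]{LO} and \cite{Lon}. We record a two-sided version.

\begin{lem}\label{lem:blocks}
Let $\Lambda_1,\Lambda_2,\dots\subset\Z$ be finite sets such that each $E(\Lambda_k)$ has Riesz bounds $A,B$ in $L^{2}(\cS)$, and let $0<\eps<A$. There are integers $M_k$ for which $E\big(\bigcup_k(M_k+\Lambda_k)\big)$ has Riesz bounds $A-\eps$ and $B+\eps$.
\end{lem}

\begin{proof}
Choose the $M_k$ inductively. By the Riemann--Lebesgue lemma we can place $M_k+\Lambda_k$ so far to the right of the earlier blocks that $\sum|\widehat{\one_{\cS}}(\lambda-\lambda')|\le2^{-k-1}\eps$, where $\lambda$ runs over the new block and $\lambda'$ over the earlier ones. In the expansion of $\int_{\cS}|\sum a_\lambda e^{2\pi i\lambda t}|^{2}dt$, the terms involving two different blocks then contribute at most $\eps\sum|a_\lambda|^{2}$ in absolute value.
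\end{proof}

In particular,
\begin{equation}\label{eq:admit}
\cS\text{ admits the pairs }(\ell_j,N_j)\iff\inf_jA_{\cS}(\ell_j,N_j)>0 .
\end{equation}

\subsection{Construction of the sets}

As in \cite{LO,Lon}, we remove arcs around the rationals. The use of prime steps and of the spacing of fractions also follows \cite{Lon}. Lemma \ref{lem:arcs} lets us apply these ideas to arbitrary monotone radii.

\begin{lem}\label{lem:set}
Let $\psi:\N\to(0,\infty)$ be non-increasing with $\sum\psi(\ell)<\infty$, and let $\eps>0$. There is a closed set $\cS$ with $|\cS|>1-\eps$ such that:
\begin{enumerate}
\item[(a)] $\cS$ admits no pairs with $N_j\psi(\ell_j)\to\infty$;
\item[(b)] $\cS$ admits any pairs $(p_j,N_j)$ in which $p_j$ is prime, $p_j\to\infty$ and $N_j\psi(p_j)\le1$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\theta=c_0\psi$, where $0<c_0\le10^{-4}$ is so small that $\Sigma:=\sum\theta(\ell)<\min(\eps/2,10^{-3})$. Define
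\[
\cS=\{t\in\T:\|\ell t\|\ge\theta(\ell)\text{ for all }\ell\in\N\}.
\]
This set is closed and $|\cS|\ge1-2\Sigma$. Since $w_\ell$ vanishes on an arc of length $2\theta(\ell)$, Lemma \ref{lem:arcs}(a) gives $A_{\cS}(\ell,N)\le1/(2N\theta(\ell))$. By \eqref{eq:admit}, this proves (a).

For (b), we claim that for every prime $p$ and every arc $I$,
\begin{equation}\label{eq:lost}
\int_I(1-w_p)=|\{t\notin\cS:pt\in I\}|\le\Big(64\Sigma+\frac{1+\log_2p}{p}\Big)|I|+8\theta(p).
\end{equation}
As $\theta(\ell)/\ell$ decreases, $\T\setminus\cS$ is the union of the open arcs of radius $\theta(\ell)/\ell$ around the \emph{reduced} fractions $k/\ell$.

Consider a finite set $\mathcal F\subset\T$ which $t\mapsto pt$ maps, in an at most $m$-to-one fashion, to fractions with denominators less than $2Q$. View $I$ as a real interval. The measure of the set of $t$ within distance $\rho$ of $\mathcal F$ for which $pt\in I\pmod1$ is at most
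\[
\frac mp\sum_y|I\cap(y-p\rho,y+p\rho)|,
\]
where $y$ runs over the rational numbers with denominators less than $2Q$. These are $(4Q^{2})^{-1}$-separated. So there are at most $1+4Q^{2}(|I|+2p\rho)$ non-zero terms, each at most $\min(|I|,2p\rho)$. Since $(u+v)\min(u,v)\le2uv$, the measure is at most
\begin{equation}\label{eq:farey}
m\big(\min(|I|/p,2\rho)+16Q^{2}\rho|I|\big).
\end{equation}

Let $Q$ run over $1,2,4,\dots$, and note that $\sum_QQ\theta(Q)\le2\Sigma$. For the reduced fractions with $p\nmid\ell$ and $Q\le\ell<2Q$, apply \eqref{eq:farey} with $m=1$ and $\rho=\theta(Q)/Q$. Use the first entry of the minimum for $Q<p$ and the second for $Q\ge p$. The total is at most
\[
\frac{1+\log_2p}{p}|I|+\frac{4\theta(p)}p+32\Sigma|I| .
\]
For those with $p\mid\ell$ and $pQ\le\ell<2pQ$, apply \eqref{eq:farey} with $m=p$ and $\rho=\theta(pQ)/(pQ)$. The total is at most
\[
\sum_Q\Big(\frac{2\theta(pQ)}Q+16Q\theta(pQ)|I|\Big)\le4\theta(p)+32\Sigma|I| .
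\]
This proves \eqref{eq:lost}.

Now let $N\psi(p)\le1$ and $M=100N$. For large $p$, \eqref{eq:lost} gives $M\int_I(1-w_p)\le1/4$ whenever $|I|=1/M$. Lemma \ref{lem:arcs}(b), with $\sigma=1$, yields $A_{\cS}(p,N)\ge1/2$. The finitely many remaining pairs have $A_{\cS}(p_j,N_j)>0$, because $|\cS|>0$ if $\eps<1$, as we may assume. So (b) follows from \eqref{eq:admit}.
\end{proof}

\subsection{Convergent rates}

For a rate $\varphi$, the series $\sum\varphi(N)/N^{2}$ and $\sum_k2^{-k}\varphi(2^{k})$ converge together. If they converge, then $\varphi(N)=o(N)$.

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
If $\varphi$ is bounded, take $\cS=\T$. Otherwise put
\[
\psi(\ell)=\sup\Big\{\frac1N\sqrt{\frac{\varphi(N)}{\ell}}:\ \varphi(N)\ge\ell\Big\}.
\]
This function is positive and non-increasing. Grouping the $N$ with $2^{k-1}<N\le2^{k}$, we get
\[
\sum_\ell\psi(\ell)\le\sum_{k\ge0}2^{1-k}\sum_{\ell\le\varphi(2^{k})}\sqrt{\frac{\varphi(2^{k})}{\ell}}\le4\sum_{k\ge0}2^{-k}\varphi(2^{k})<\infty .
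\]
Let $\cS$ be given by Lemma \ref{lem:set}. If $\ell_j=o(\varphi(N_j))$, then $N_j\psi(\ell_j)\ge\sqrt{\varphi(N_j)/\ell_j}$ for large $j$. This tends to infinity, so $\cS$ does not admit these pairs.

The sequence $\sqrt{\varphi(N)}/N$ tends to zero, so at infinitely many $N$ it is at least as large as all its later terms. For each such $N$ take a prime $p\in(\varphi(N),2\varphi(N)]$. Only integers larger than $N$ enter the supremum defining $\psi(p)$. Hence $\psi(p)\le N^{-1}\sqrt{\varphi(N)/p}\le1/N$. By Lemma \ref{lem:set}(b), $\cS\in\cA(\varphi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:order}, necessity]
Suppose that (a) and (b) both fail. Then there are $N_j$ with $\varphi_1(N_j)>j\varphi_2(jN_j)$, and necessarily $N_j\to\infty$. Choose a concave function $h$ on $[0,\infty)$, with $h(0)=1$, which increases to infinity so slowly that
\[
h(jN_j)\le j\quad(j\ge2),\qquad\sum h(N)^{2}\varphi_2(N)/N^{2}<\infty .
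\]
By concavity, $h(N)/N$ is non-increasing. Put
\[
\psi(\ell)=\sup\{h(N)/N:\ h(N)\varphi_2(N)\ge\ell\}.
\]
As before, $\psi$ is positive and non-increasing, and $\sum\psi(\ell)\le\sum_k2^{1-k}h(2^{k})^{2}\varphi_2(2^{k})<\infty$. Let $\cS$ be given by Lemma \ref{lem:set}. If $\ell=O(\varphi_2(N))$ and $N$ is large, then $N\psi(\ell)\ge h(N)$. So $\cS\notin\cA(\varphi_2)$.

For $j\ge2$ take a prime $p_j\in(\varphi_1(N_j),2\varphi_1(N_j)]$. Since $p_j>h(jN_j)\varphi_2(jN_j)$, only integers $N>jN_j$ enter the supremum defining $\psi(p_j)$. Thus $\psi(p_j)\le h(jN_j)/(jN_j)\le1/N_j$, and $\cS\in\cA(\varphi_1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:every}, second part]
Choose $N_j$ with $\varphi(N_j)\le2^{-j}N_j$, and put
\[
\psi(\ell)=\sum_{j:\ j\varphi(N_j)\ge\ell}\frac j{N_j}.
\]
This function is positive and non-increasing, and $\sum\psi(\ell)\le\sum j^{2}2^{-j}<\infty$. If $\ell_N=O(\varphi(N))$, then $N_j\psi(\ell_{N_j})\ge j$ for large $j$. Apply Lemma \ref{lem:set}(a).
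\end{proof}

\subsection{Divergent rates}

\begin{lem}\label{lem:step}
For every $\eps>0$ there is $C(\eps)$ with the following property. Let $g:\N\to\N$ be non-decreasing, with $\sum_{\ell\le Q}1/g(\ell)\ge C(\eps)$. Then for every measurable $\cS\subset\T$ there is $\ell\le Q$ such that
\[
\Big|\int_{\cS}|P(\ell t)|^{2}dt-|\cS|\Big|\le\eps\qquad\text{for all }P\in\cP_{g(\ell)}.
\]
\end{lem}

\begin{proof}
Let $K=\lceil8\pi/\eps\rceil$, $\psi=1/(Kg)$ and $\Psi=\sum_{\ell\le Q}\psi(\ell)$. Suppose that no $\ell\le Q$ works. By Lemma \ref{lem:arcs}(b) and \eqref{eq:change}, for each $\ell\le Q$ there is an arc $I_\ell$ of length $\psi(\ell)$ with
\[
\Big|\int_{\cS}\big(\one_{I_\ell}(\ell t)-|I_\ell|\big)dt\Big|=\Big|\int_{I_\ell}w_\ell-|\cS||I_\ell|\Big|>\frac\eps2\psi(\ell).
\]
The integral on the left has constant sign on a set of $\ell$'s over which $\sum\psi(\ell)\ge\Psi/2$. Replace all the other arcs by the empty arc. Theorem \ref{thm:moving} gives $\eps\Psi/4\le C\sqrt{\Psi\log(2+\Psi)}$. So $\sum_{\ell\le Q}1/g(\ell)=K\Psi$ is bounded in terms of $\eps$.
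\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
The rate $\varphi$ is unbounded, so for $k\in\N$ we may define $g_k(\ell)=\min\{N:\varphi(N)\ge k\ell\}$. We have
\[
\sum_\ell\frac1{g_k(\ell)}=\sum_\ell\sum_{N\ge g_k(\ell)}\frac1{N(N+1)}=\sum_N\frac{\lfloor\varphi(N)/k\rfloor}{N(N+1)}=\infty .
\]
By Lemma \ref{lem:step} there is $\ell_k$ such that the progression of step $\ell_k$ and length $N_k=g_k(\ell_k)$ has Riesz bounds $|\cS|\pm\eps/2$. Since $\varphi(N_k)\ge k\ell_k$, we have $N_k\to\infty$ and $\ell_k=o(\varphi(N_k))$. Now apply Lemma \ref{lem:blocks}.
\end{proof}

This also proves the sufficiency of (a) in Theorem \ref{thm:order}.

\begin{proof}[Proof of Theorem \ref{thm:every}, first part]
For each $N$, apply Lemma \ref{lem:step} with $\eps/2$, the constant function $g=N$, and $Q=\lceil C(\eps/2)\rceil N$. Unite the resulting progressions by Lemma \ref{lem:blocks}.
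\end{proof}

\section{Moving targets}\label{sec:moving}

We begin by describing the plan. The set $\{t:qt\in I_q\}$ consists of $q$ equally spaced arcs, and the direct second moment estimate loses a divisor function because of overlaps between such sets. For a fixed target, Schmidt \cite{Sch} avoids this loss by discarding some of the arcs according to a coprimality condition. Deletions adapted to a fixed shift are also used in \cite{OAI}.

For arbitrary targets we discard the arcs which many other denominators single out. Lemma \ref{lem:popular} shows that few overlaps survive.

\subsection{Popular residues}

Fix a real sequence $x_1,x_2,\dots$. For coprime integers $1\le b<a$, let $n(a,b)$ be an integer nearest to $bx_a-ax_b$. Define $\kappa(a,b)\in\Z/a\Z$ by
\[
b\,\kappa(a,b)\equiv-n(a,b)\pmod a .
\]

\begin{defn*}
A residue $k\bmod a$ is \emph{popular} if $\kappa(a,b)=k$ for more than $a^{1/4}$ values of $b$.
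\end{defn*}

There are at most $a^{3/4}$ popular residues modulo $a$.

\begin{lem}\label{lem:popular}
Let $X\ge2$ be an integer and let $\delta>0$. Let $H$ be the set of coprime pairs $(a,b)$, with $1\le b<a$ and $X/2\le a<X$, such that $\|bx_a-ax_b\|\le\delta$ and $\kappa(a,b)$ is not popular. Then
\[
\#H\le CX^{2}\big(\delta^{1/8}+X^{-1/8}\big).
\]
\end{lem}

\begin{proof}
\emph{Step 1: reduction to triples.} Consider the triples $(a,b,b')$ with $(a,b),(a,b')\in H$. By the Cauchy--Schwarz inequality there are at least $(\#H)^{2}/X$ of them. To each we attach the rational number
\[
s_{b,b'}(a)=\frac{b'n(a,b)-b\,n(a,b')}{a}.
\]
The numerator is congruent to $bb'(\kappa(a,b')-\kappa(a,b))$ modulo $a$, and $bb'$ is coprime to $a$. So the reduced denominator of $s_{b,b'}(a)$ is the order of $\kappa(a,b')-\kappa(a,b)$ in the additive group $\Z/a\Z$. Call the triple \emph{generic} if this denominator exceeds $X^{1/4}$.

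At most $X^{1/2}$ elements of $\Z/a\Z$ have order at most $X^{1/4}$. A residue which is not popular equals $\kappa(a,b')$ for at most $X^{1/4}$ values of $b'$. Hence at most $X^{3/4}\#H$ triples are not generic. Write the number of generic triples as $\eta X^{3}$, so that $\eta\le1$. Then $(\#H)^{2}\le X^{7/4}\#H+\eta X^{4}$, and so
\[
\#H\le X^{7/4}+\eta^{1/2}X^{2}.
\]
It therefore suffices to assume $\eta>12X^{-1/4}$ and to prove that $\eta\le C\delta^{1/4}$. Set
\[
m=\lfloor\eta X/6\rfloor\ge\eta X/12>X^{3/4},\qquad R=\lceil8X/m\rceil\le97/\eta .
\]

\emph{Step 2: many pairs break many relations.} By a \emph{relation} we mean an integer sextuple $(a_1,a_2,a_3,a_4,u,v)$ with $X/2\le a_i<X$, $|u|,|v|<R$ and
\begin{equation}\label{eq:relation}
a_3-a_4=2ua_1+2va_2 .
\end{equation}
There are at most $4R^{2}X^{3}$ relations. A pair $(b,b')$ \emph{breaks} the relation if $(a_i,b),(a_i,b')\in H$ for $i=1,\dots,4$ and, with $s=s_{b,b'}$,
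\begin{equation}\label{eq:break}
a_3s(a_3)-a_4s(a_4)\ne2ua_1s(a_1)+2va_2s(a_2).
\end{equation}

At least $\eta X^{2}/2$ pairs $(b,b')$ extend to a generic triple $(a,b,b')$ for at least $\eta X/2$ values of $a$. We claim that each such pair breaks at least $m^{3}$ relations.

Fix the pair and take $3m$ of these values of $a$. Arrange them so that $s(a)$ is non-decreasing, and split them into three consecutive groups $B_1,B_2,B_3$ of size $m$. A value of $s$ with reduced denominator $d>X^{1/4}$ is taken only at multiples of $d$, hence fewer than $X^{3/4}<m$ times. So $s$ is not constant on $B_2$. Consequently, for any $a_1\in B_1$ and $a_2\in B_3$ we have $s(a_1)<s(a_2)$, and the values of $s$ on $B_2$ lie in $[s(a_1),s(a_2)]$.

Fix such $a_1,a_2$, and consider the map
\[
(a,i,j)\mapsto a+2ia_1+2ja_2\qquad(a\in B_2,\ 0\le i,j<R).
\]
Its domain has $mR^{2}\ge8RX$ elements, and its values are positive integers less than $4RX$. By Cauchy--Schwarz, at least $(mR^{2})^{2}/(4RX)-mR^{2}\ge mR^{2}$ ordered pairs of distinct elements have the same image. Each of them gives a solution of \eqref{eq:relation} with $a_3,a_4\in B_2$ and $(u,v)\ne(0,0)$, and each solution arises at most $R^{2}$ times. So there are at least $m$ such solutions $(a_3,a_4,u,v)$.

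All of them satisfy \eqref{eq:break}. Indeed, by \eqref{eq:relation}, condition \eqref{eq:break} is unaffected by an affine change of $s$. We may thus assume that $s(a_1)=0$, $s(a_2)=1$ and $s(a_3),s(a_4)\in[0,1]$. The left side of \eqref{eq:break} then has modulus less than $X$, while the right side has modulus $2|v|a_2\ge|v|X$. Equality would force $v=0$. Then \eqref{eq:relation} would give $|u|X\le|a_3-a_4|<X$, so $u=0$ too, a contradiction. As there are $m^{2}$ choices of $(a_1,a_2)$, the claim follows.

\emph{Step 3: a broken relation has few common neighbours.} By averaging, some relation is broken by at least
\[
\frac{(\eta X^{2}/2)\,m^{3}}{4R^{2}X^{3}}\ge c\,\eta^{6}X^{2}
\]
pairs $(b,b')$. Fix this relation, and let $T$ be the set of $b$ with $(a_i,b)\in H$ for $i=1,\dots,4$. Then $\#T\ge c\,\eta^{3}X$. For $b\in T$ put
\[
f(b)=n(a_3,b)-n(a_4,b)-2u\,n(a_1,b)-2v\,n(a_2,b),
\]
and let $\omega=x_{a_3}-x_{a_4}-2ux_{a_1}-2vx_{a_2}$. Each $n(a_i,b)$ is within $\delta$ of $bx_{a_i}-a_ix_b$, and the terms containing $x_b$ cancel by \eqref{eq:relation}. Therefore
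\[
|f(b)-b\omega|\le4R\delta\qquad(b\in T).
\]
So the origin and the lattice points $(b,f(b))$, $b\in T$, lie in a parallelogram of area $8RX\delta$.

Inequality \eqref{eq:break} says precisely that $b'f(b)-bf(b')\ne0$. Hence these $\#T+1$ points are not collinear, and in particular $\#T\ge2$. By Pick's theorem their convex hull has area at least $(\#T-1)/2\ge\#T/4$. We conclude that
\[
c\,\eta^{3}X\le\#T\le32RX\delta\le CX\delta/\eta,
\]
which gives $\eta\le C\delta^{1/4}$.
\end{proof}

\begin{rem*}
Step 3 is a geometric form of Vinogradov's lemma. Approximate relations between phases of a related kind are studied, for a different purpose, by Walsh \cite{Wal}.
\end{rem*}

\subsection{Overlaps}

We keep the notation of Theorem \ref{thm:moving}, and may assume that the arcs are open. Let $\gamma_q\in\R$ represent the centre of $I_q$; it is arbitrary if $I_q$ is empty. The set $U_q=\{t:qt\in I_q\}$ is the disjoint union of the arcs $U_{q,k}$, $k\in\Z/q\Z$, with centre $(\gamma_q+k)/q$ and length $|I_q|/q$. The first part of the next lemma is standard, cf.\ \cite{MR}.

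\begin{lem}\label{lem:overlap}
Let $q=da$ and $r=db$, where $b<a$ are coprime.
\begin{enumerate}
\item[(a)] $|U_q\cap U_r|\le|I_q||I_r|+\psi(q)/a$.
\item[(b)] If $U_{q,k}$ meets $U_r$, then $|b\gamma_q-a\gamma_r-n|<a\psi(r)$ for some integer $n\equiv-bk\pmod a$.
\end{enumerate}
\end{lem}

\begin{proof}
Lift the arcs to $\R$. The difference of two centres is
\[
\frac{\gamma_q+k}q-\frac{\gamma_r+l}r=\frac{b\gamma_q-a\gamma_r-n}{dab},\qquad n=al-bk .
\]
If the two intervals meet, then $|b\gamma_q-a\gamma_r-n|<\frac12(b|I_q|+a|I_r|)\le a\psi(r)$. This proves (b).

Let $h(y)$ be the length of the intersection of two intervals of lengths $|I_q|/q$ and $|I_r|/r$ whose centres differ by $y$. For $0\le k<q$ and $l\in\Z$, each integer $n$ occurs exactly $d$ times. The sets $\{h>z\}$ are intervals, so
\[
|U_q\cap U_r|=d\sum_{n\in\Z}h\Big(\frac{b\gamma_q-a\gamma_r-n}{dab}\Big)\le d\Big(dab\int_\R h+\max h\Big).
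\]
Since $\int h=|I_q||I_r|/(d^{2}ab)$ and $\max h\le\psi(q)/(da)$, we obtain (a).
\end{proof}

\subsection{Proving Theorem \ref{thm:moving}}

\begin{proof}[Proof of Theorem \ref{thm:moving}]
The integral is at most $2\Psi$, so we may assume $\Psi\ge2$. Put $Y=\Psi^{4}\ge16$. By monotonicity, for all $n\le Q$,
\begin{equation}\label{eq:mono}
\psi(n)\le\frac\Psi n,\qquad\sum_{j\le Q/n}\psi(jn)\le\frac\Psi n .
\end{equation}

\emph{Discarding arcs.} Let $q\le Q$. Discard $U_{q,k}$ if there is a factorization $q=da$, with $a>Y$, such that $k\bmod a$ is popular for the sequence $x_n=\gamma_{dn}$. Let $V_q$ be the union of the remaining arcs of $U_q$, and put
\[
F=\sum_{q\le Q}\one_{U_q},\qquad G=\sum_{q\le Q}\one_{V_q},\qquad\mu=\sum_{q\le Q}|I_q|\le\Psi .
\]
Each factorization removes a proportion at most $a^{-1/4}$ of the arcs. By \eqref{eq:mono},
\begin{equation}\label{eq:first}
\int_\T(F-G)\le\sum_{a>Y}a^{-1/4}\sum_{d\le Q/a}\psi(da)\le\Psi\sum_{a>Y}a^{-5/4}\le C .
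\end{equation}

\emph{The second moment.} Lemma \ref{lem:overlap}(a) gives
\begin{equation}\label{eq:second}
\int_\T G^{2}\le\mu^{2}+\Psi+2Z,\qquad Z=\sum\frac{\psi(da)}a .
\end{equation}
Here the sum runs over the triples $(d,a,b)$ such that $da\le Q$, the integers $b<a$ are coprime, and $V_{da}$ meets $U_{db}$. We split it into three ranges.

First let $\min(a,d)\le Y$. There are fewer than $a$ values of $b$, so by \eqref{eq:mono} this range contributes at most
\[
2\sum_{n\le Y}\frac\Psi n\le C\Psi\log\Psi .
\]

Next let $b\le ad^{-1/4}$. This range contributes at most
\[
\sum_dd^{-1/4}\sum_{a\le Q/d}\psi(da)\le\Psi\sum_dd^{-5/4}\le C\Psi .
\]

In the remaining range $a,d>Y$ and $b>ad^{-1/4}$. Since $\Psi<d^{1/4}$,
\[
a\psi(db)\le\frac{a\Psi}{db}\le d^{-1/2}<\frac14 .
\]
Take the sequence $x_n=\gamma_{dn}$, and let $U_{da,k}$ be an arc which was not discarded and which meets $U_{db}$. The integer provided by Lemma \ref{lem:overlap}(b) is within $1/4$ of $bx_a-ax_b$, so it equals $n(a,b)$. It follows that $\|bx_a-ax_b\|\le d^{-1/2}$ and $k\equiv\kappa(a,b)\pmod a$. As the arc was not discarded, $\kappa(a,b)$ is not popular.

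Let $D$ be a power of two. By Lemma \ref{lem:popular}, with $X=2D$ and $\delta=d^{-1/2}$, for each $d$ there are at most $CD^{2}(d^{-1/16}+D^{-1/8})$ pairs $(a,b)$ in this range with $D\le a<2D$. Each contributes at most $\psi(dD)/D$. So the third range contributes at most
\[
C\sum_{dD\le Q}D\psi(dD)\big(d^{-1/16}+D^{-1/8}\big).
\]
For fixed $d$ we have $\sum_DD\psi(dD)\le2\sum_{a\le Q/d}\psi(da)\le2\Psi/d$. For fixed $D$ we have $\sum_dD\psi(dD)\le\Psi$. Both $\sum_dd^{-17/16}$ and the dyadic sum $\sum_DD^{-1/8}$ converge, so the contribution is at most $C\Psi$.

Altogether $Z\le C\Psi\log\Psi$. By \eqref{eq:first}, $\int G\ge\mu-C$. Combining this with \eqref{eq:second},
\[
\int_\T(G-\mu)^{2}=\int_\T G^{2}-2\mu\int_\T G+\mu^{2}\le C\Psi\log\Psi .
\]
Finally, $\|F-\mu\|_{L^{1}}\le\|F-G\|_{L^{1}}+\|G-\mu\|_{L^{2}}\le C\sqrt{\Psi\log\Psi}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:khintchine}]
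Let $F_Q(t)$ be the counting function, and let $\mu_Q=2\sum_{q\le Q}\psi(q)$. Let $Q_k$ be the least $Q$ with $\mu_Q\ge k^{4}$, so that $\mu_{Q_k}\le k^{4}+1$. Theorem \ref{thm:moving}, applied to $2\psi$, gives
\[
\sum_k\big\|F_{Q_k}/\mu_{Q_k}-1\big\|_{L^{1}}\le C\sum_kk^{-2}\sqrt{\log(k+2)}<\infty .
\]
Hence $F_{Q_k}/\mu_{Q_k}\to1$ almost everywhere. Both $F_Q$ and $\mu_Q$ are non-decreasing in $Q$, and $\mu_{Q_{k+1}}/\mu_{Q_k}\to1$. So the convergence holds along all $Q$.
\end{proof}

\section{The multiplicity function}\label{sec:mult}

It remains to prove Theorem \ref{thm:structure} and one implication of Theorem \ref{thm:order}. We use the following classical result.

\begin{thm*}[Logvinenko and Sereda \cite{LS}, see also \cite{Kov}]
For all $\delta,L>0$ there is $c(\delta,L)>0$ with the following property. Let $N>0$, and let $W\subset\R$ be a measurable set with $|W\cap I|\ge\delta|I|$ for all intervals $I$ of length $L/N$. If the Fourier transform of $f\in L^{2}(\R)$ is supported in an interval of length $N$, then $\int_W|f|^{2}\ge c(\delta,L)\int_\R|f|^{2}$.
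\end{thm*}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
Suppose that $\cS\in\cA(\varphi)$. By \eqref{eq:admit} there are pairs with $\ell_j=O(\varphi(N_j))$ and $A_{\cS}(\ell_j,N_j)\ge A>0$. Put $L=2/A$ and drop the pairs with $N_j<L$. If $|I|=L/N_j$, then Lemma \ref{lem:arcs}(a) gives
\[
\int_Iw_{\ell_j}\ge\frac A{2N_j}=\frac{A^{2}}4|I| .
\]

Conversely, assume \eqref{eq:thick}, and take $j$ with $N_j\ge L$. Since $w_{\ell_j}\le1$, the periodic set $W=\{\tau\in\R:w_{\ell_j}(\tau)\ge\delta/2\}$ satisfies $|W\cap I|\ge\delta|I|/2$ for all intervals $I$ of length $L/N_j$. Let $u(t)=\int_0^1e^{2\pi i\xi t}d\xi$, so that $\sum_{k\in\Z}|u(t+k)|^{2}=1$. For $P\in\cP_{N_j}$, the function $Pu$ has norm $1$ in $L^{2}(\R)$ and spectrum in $[1,N_j+1]$. Therefore
\[
\int_\T|P|^{2}w_{\ell_j}\ge\frac\delta2\int_{W\cap[0,1]}|P|^{2}=\frac\delta2\int_W|Pu|^{2}\ge\frac\delta2\,c(\delta/2,L).
\]
By \eqref{eq:admit}, $\cS\in\cA(\varphi)$.
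\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:order}, sufficiency of \textup{(b)}]
Let $\cS\in\cA(\varphi_1)$, and take $\delta$, $L$ and $(\ell_j,N_j)$ from Theorem \ref{thm:structure}. The pairs $(\ell_j,KN_j)$ satisfy \eqref{eq:thick} with $KL$ in place of $L$, and $\ell_j=O(\varphi_2(KN_j))$ by (b). Applying Theorem \ref{thm:structure} again, we get $\cS\in\cA(\varphi_2)$.
\end{proof}

\end{document}
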